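\documentclass[conference, 10pt]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{bm}
\usepackage{dsfont}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\braket}[2]{\langle #1|#2\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\Esp}{E_{\text{sp}}}
\newcommand{\Er}{E_{\text{r}}}
\newcommand{\Ef}{E_{\text{f}}}
\newcommand{\Eloc}{E_{\text{loc}}}
\newcommand{\Pem}{\mathsf{P}_{\text{e}|m}}
\newcommand{\Pemax}{\mathsf{P}_{\text{e,max}}}

\begin{document}
\title{Entangled Codewords and the Failure of the Sphere Packing Bound for Quantum Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Above the critical rate, the reliability function of a classical-quantum channel equals its sphere packing exponent. For a general quantum channel this exponent can be regularized, and the regularized value is achievable at high rates. We show that it is not an upper bound. We first prove that it does bound every code whose entanglement is confined to blocks of sublinear length. We then give a weaker bound, valid for all codes, which has the form of Viterbi's exponent for convolutional codes. Finally, we construct finite dimensional channels for which codewords entangled over the whole block beat the regularized sphere packing exponent by an arbitrarily large factor, and attain the weaker bound up to a factor arbitrarily close to one. The failure also occurs above the critical rate. Thus, unlike the capacity, the reliability function of a quantum channel cannot be obtained by regularizing the classical-quantum theory.
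\end{abstract}

\section{Introduction}

The sphere packing bound of Shannon, Gallager and Berlekamp \cite{sgb} was proved for classical-quantum channels by Dalai \cite{dalai}, and for constant composition codes over these channels by Dalai and Winter \cite{dw}. The matching random coding bound, known for pure states since the work of Burnashev and Holevo \cite{bh}, was established in general by Renes \cite{renes} and by Li and Yang \cite{ly}. The reliability function of a classical-quantum channel is therefore known above the critical rate, where it is a Legendre transform of Gallager's function $E_0$.

For a general quantum channel, the codewords may be entangled across the channel uses. The standard way to account for this is regularization: one treats $k$ uses as a single classical-quantum channel and lets $k$ grow. This gives the capacity \cite{holevo}, \cite{sw}. It also gives the strong converse exponent above capacity (see \cite{mo} and \cite[App. E]{ct}). Below capacity it gives an achievable error exponent, and the natural expectation is that the regularized sphere packing bound provides the matching converse. For the quantum erasure channel the expected answer is correct at high rates \cite{wilde}. To our knowledge, the general question was open. The superadditivity of R\'enyi information found in \cite{cb} for entanglement-assisted coding is a different matter, since regularization absorbs any gain of that kind.

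In this paper, we answer the question in the negative and identify the bound that survives. The regularized sphere packing bound holds for every channel as long as the codewords are entangled only within blocks of sublinear length (Theorem \ref{th:local}). For arbitrary codewords one has a weaker bound, obtained by intersecting $E_0$ with a ray (Theorem \ref{th:focus}). Our main results are that the sphere packing bound can be exceeded by an arbitrarily large factor, while the weaker bound is essentially attained (Theorem \ref{th:main}), and that the failure extends to rates above the critical one (Theorem \ref{th:high}). In all our examples entanglement does not increase the capacity.

The proofs of the two upper bounds adapt known methods. The construction borrows from retro-correctable channels \cite{bdss} the idea of a hidden measurement outcome which a receiver holding entanglement can learn. It is also related to Duan's activation of zero-error capacity by a noiseless quantum channel \cite{duan}. What we add is that the entanglement is sent through a noisy channel, protected by a code with a sharp threshold, together with an estimate of $E_0$ that holds for all entangled inputs.

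\section{Definitions}

Let $\mathcal{N}$ be a quantum channel between finite dimensional spaces, with output dimension $D$ and classical capacity $C\leq \log D$. Logarithms are natural. A code of length $n$ consists of $M$ input states $\tau_1,\ldots,\tau_M$ for $\mathcal{N}^{\otimes n}$ and of positive operators $\Pi_1,\ldots,\Pi_M$ with $\sum_m\Pi_m\leq\mathds{1}$. There is no feedback and no prior entanglement. The rate is $(\log M)/n$. With $\bm{S}_m=\mathcal{N}^{\otimes n}(\tau_m)$, we set
\begin{equation*}
\Pem=1-\Tr \Pi_m\bm{S}_m,\qquad \Pemax=\max_m\Pem .
\end{equation*}
The reliability function $E(R)$ is the supremum of
\begin{equation*}
\limsup_{n\to\infty}-\frac1n\log\Pemax
\end{equation*}
over all sequences of codes of rate at least $R$.

We call a sequence of codes \emph{locally entangled} if, for each $n$, the $n$ uses can be partitioned into blocks of maximum length $o(n)$ so that every $\tau_m$ is a tensor product over the blocks. The same supremum, restricted to these sequences, is denoted by $\Eloc(R)$.

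Throughout the paper, $\rho\geq0$ and $s\in[0,1)$ are related by $s=\rho/(1+\rho)$. The regularized Gallager function is $E_0(\rho)=\sup_k E_0^{(k)}(\rho)/k$, where
\begin{equation*}
E_0^{(k)}(\rho)=\min_F\max_\tau\left[-(1+\rho)\log\Tr \mathcal{N}^{\otimes k}(\tau)^{1-s}F^{s}\right].
\end{equation*}
Here $F$ runs over the states of the $k$-fold output space and $\tau$ over the states of the $k$-fold input space. Thus, for every $k$ and $\rho$ there is a state $F$ such that
\begin{equation}
\Tr \mathcal{N}^{\otimes k}(\tau)^{1-s}F^{s}\geq e^{-k(1-s)E_0(\rho)}\quad\text{for all }\tau .
\label{eq:center}
\end{equation}
The regularized sphere packing and random coding exponents are
\begin{align*}
\Esp(R)&=\sup_{\rho\geq0}\,[E_0(\rho)-\rho R],\\
\Er(R)&=\sup_{0\leq\rho\leq1}[E_0(\rho)-\rho R].
\end{align*}
As usual, we say that $R$ is \emph{above the critical rate} if $\Esp(R)=\Er(R)$.

Any finite set of inputs of $\mathcal{N}^{\otimes k}$ defines a classical-quantum channel, whose Gallager function is the above min-max with $\tau$ restricted to that set \cite[Th. 6]{dalai}. By compactness of the set of states $F$, the supremum over finite sets equals $E_0^{(k)}$. Hence the random coding bound of \cite{renes}, \cite{ly} gives
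\begin{equation}
\Er(R)\leq\Eloc(R)\leq E(R).
\label{eq:rc}
\end{equation}

We will often use that, for $0<s<1$, the quantity $\Tr S^{1-s}F^s$ is monotone and concave in each of the positive operators $S$ and $F$, and that $\Tr S^{1-s}\geq1$ for a state $S$.

\section{Sphere Packing Bound for Locally Entangled Codes}

\begin{theorem}
\label{th:local}
For every quantum channel and all $0<\varepsilon<R$,
\begin{equation*}
\Eloc(R)\leq\Esp(R-\varepsilon).
\end{equation*}
\end{theorem}

\begin{remark}
Since $\Esp$ is convex, $\varepsilon$ can be dropped in the interior of the region where $\Esp$ is finite. There, by \eqref{eq:rc}, $\Eloc(R)=\Esp(R)$ above the critical rate. So the regularized formula is exact for locally entangled codes.
\end{remark}

\begin{IEEEproof}
We follow the scheme of \cite{sgb}, \cite{dalai}. Assume that $\Esp(R-\varepsilon)$ is finite and put $R'=R-\varepsilon/2$. Choose $h<1/2$, the reciprocal of an integer, so small that $\rho_h=(1-h)/h$ satisfies
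\begin{equation}
\rho_h\,\varepsilon/2>\Esp(R-\varepsilon).
\label{eq:h}
\end{equation}
Let $g$ be a multiple of $1/h$. We call the numbers $1/g,\ldots,(g-1)/g$ the grid.

Consider a locally entangled sequence of codes. Let $\ell_n=o(n)$ be the larger of $\sqrt n$ and the maximum block length. By merging blocks we may assume that all their lengths $k_t$ lie between $\ell_n$ and $3\ell_n$, so that there are at most $\sqrt n$ blocks. For block $t$, let $F_t$ be the average of $g$ states: the maximally mixed one, and the $g-1$ states given by \eqref{eq:center} for $s$ in the grid. Put $\bm{F}=\bigotimes_tF_t$. Some message $m$ satisfies $\Tr\Pi_m\bm{F}\leq e^{-nR}$. For this message define
\begin{equation*}
\mu(s)=\log\Tr\bm{S}_m^{1-s}\bm{F}^s=\sum_t\mu_t(s),
\end{equation*}
where $\mu_t$ is the contribution of block $t$. By monotonicity and H\"older's inequality,
\begin{equation}
-s(k_t\log D+\log g)\leq\mu_t(s)\leq0,\qquad 0\leq s\leq1,
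\label{eq:mut}
\end{equation}
and, for $s$ in the grid,
\begin{equation}
\mu(s)\geq-n(1-s)E_0(\rho)-\sqrt n\log g .
\label{eq:grid}
\end{equation}

Expanding in the eigenbases of the two states \cite{ns}, we can write $\mu_t(s)=\log\sum_\omega P_t(\omega)^{1-s}Q_t(\omega)^s$ for two probability distributions $P_t$ and $Q_t$. Then $\mu_t''(s)$ is the variance of $Z_t=\log(Q_t/P_t)$ under the distribution proportional to $P_t^{1-s}Q_t^s$. For $h\leq s\leq1-h$, under this distribution,
\begin{equation*}
\mathbb{E}\,e^{\pm hZ_t}=e^{\mu_t(s\pm h)-\mu_t(s)}\leq gD^{k_t}
\end{equation*}
by \eqref{eq:mut}. Hence $|Z_t|$ exceeds $(\log(gD^{k_t})+x)/h$ with probability at most $2e^{-x}$, and $\mu_t''(s)=O(k_t^2)$. It follows that $\mu''(s)=O(n\ell_n)=o(n^2)$, uniformly on $[h,1-h]$.

Now put
\begin{equation*}
\alpha(s)=-\mu(s)+s\mu'(s),\quad \beta(s)=-\mu(s)-(1-s)\mu'(s).
\end{equation*}
These are the relative entropies of the tilted distribution from $\prod_t P_t$ and from $\prod_t Q_t$. They are non-negative, and
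\begin{equation}
(1-s)\alpha(s)+s\beta(s)=-\mu(s).
\label{eq:ab}
\end{equation}
The quantum Shannon--Gallager--Berlekamp inequality \cite{dalai} states that, for each $0<s<1$, at least one of
\begin{align*}
\Pem&\geq\tfrac18\exp\big[-\alpha(s)-s\sqrt{2\mu''(s)}\,\big],\\
\Tr\Pi_m\bm{F}&\geq\tfrac18\exp\big[-\beta(s)-(1-s)\sqrt{2\mu''(s)}\,\big]
\end{align*}
holds. So, for large $n$, any $s\in[h,1-h]$ with $\beta(s)\leq nR'$ gives
\begin{equation}
-\log\Pemax\leq\alpha(s)+o(n).
\label{eq:alpha}
\end{equation}

We claim that $\beta(1-h)\leq nR'$ for all large $n$. Otherwise, \eqref{eq:ab} gives $-\mu(1-h)>(1-h)nR'$ for infinitely many $n$. Then \eqref{eq:grid} gives $E_0(\rho_h)\geq\rho_hR'$, which contradicts \eqref{eq:h}.

If also $\beta(h)\leq nR'$, we use $s=h$. By \eqref{eq:mut} and \eqref{eq:ab}, $\alpha(h)\leq2hn\log D+o(n)$. In the remaining case there is an $s\in[h,1-h]$ with $\beta(s)=nR'$, and for this $s$
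\begin{equation}
\alpha(s)=\frac{-\mu(s)-snR'}{1-s}.
\label{eq:legendre}
\end{equation}
The function $\mu$ is convex and, on $[0,1]$, takes values between $-n\log D-o(n)$ and $0$. Hence, for large $n$, the right hand side of \eqref{eq:legendre} has derivative at most $cn$ in modulus on $[h,1-h]$, where $c$ depends only on $h$, $D$ and $R$. Moving $s$ to the nearest grid point and using \eqref{eq:grid}, we get $\alpha(s)\leq n\Esp(R')+cn/g+o(n)$.

In both cases, since $0\leq\Esp(R')\leq\Esp(R-\varepsilon)$, equation \eqref{eq:alpha} bounds the exponent of the sequence by
\begin{equation*}
\Esp(R-\varepsilon)+2h\log D+c/g .
\end{equation*}
We conclude by letting $g\to\infty$ and then $h\to0$.
\end{IEEEproof}

\section{A Bound for Arbitrary Codes}

The product structure of the codewords was used above to make $\mu''$ small. Without it, we still have the following bound.

\begin{theorem}
\label{th:focus}
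For every quantum channel and all $R>0$, we have $E(R)\leq\Ef(R)$, where
\begin{equation*}
\Ef(R)=\inf\{E_0(\rho):\ \rho>0,\ E_0(\rho)<\rho R\}.
\end{equation*}
\end{theorem}

\begin{remark}
The curve $(E_0(\rho)/\rho,\,E_0(\rho))$ is known in classical information theory as Viterbi's exponent for convolutional codes \cite{viterbi} and as Sahai's uncertainty-focusing bound \cite{sahai}. There it measures reliability with respect to constraint length or delay, and it is generally out of reach for block codes. The proof below is a standard use of data processing (cf.~\cite{pv}). Its interest here is that it turns out to be sharp.
\end{remark}

\begin{IEEEproof}
Let $E_0(\rho)<\rho R$, and take $F$ as in \eqref{eq:center} with $k=n$. Some message $m$ satisfies $\Tr\Pi_mF\leq e^{-nR}$. The quantity $\Tr \bm{S}_m^{1-s}F^s$ cannot decrease under a measurement \cite{petz}. Using the measurement $\{\Pi_m,\mathds{1}-\Pi_m\}$, we find
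\begin{equation*}
e^{-n(1-s)E_0(\rho)}\leq e^{-nsR}+\Pemax^{1-s}.
\end{equation*}
Since $(1-s)E_0(\rho)<sR$, the first term on the right is negligible as $n\to\infty$. Hence $E(R)\leq E_0(\rho)$.
\end{IEEEproof}

\section{A Channel with a Hidden Outcome}
\label{sec:channel}

We now define the channels used in the rest of the paper. Fix $0<\delta\leq1/2$, a prime $q$ and an integer $d$ such that
\begin{equation}
q^\delta\geq16,\qquad d^\delta\geq2q,
\label{eq:qd}
\end{equation}
and put $\kappa=\log\big(4dq(q+1)\big)$. The other parameters are an integer $K\geq2$, two probabilities $p,r\in(0,1)$, and unit vectors $u_1,\ldots,u_K\in\mathbb{C}^K$. It is important that $\kappa$ depends on none of these.

Let $e_1,\ldots,e_q$ be an orthonormal basis of $\mathbb{C}^q$. In $\mathbb{C}^K\oplus\mathbb{C}^q$, define
\begin{equation*}
\psi_{i,j}=\sqrt{1-p}\,u_i+\sqrt p\,e_j .
\end{equation*}
Since $q$ is prime, $\mathbb{C}^q$ has $q+1$ mutually unbiased bases $\{\phi_{y,j}\}_j$, $y=0,\ldots,q$. They satisfy \cite{kr}
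\begin{equation}
\sum_{y,j}\proj{\phi_{y,j}}^{\otimes2}=\mathds{1}+W,
\label{eq:design}
\end{equation}
where $W$ is the swap operator.

The channel is $\mathcal{N}=\mathcal{M}\otimes\mathcal{T}$. The input of $\mathcal{M}$ consists of a \emph{data} register $\mathbb{C}^K$ and a \emph{control} register $\mathbb{C}^q$. The data is measured in the standard basis, with outcome $i$. The control is measured in a uniformly chosen basis $y$, with outcome $j$. The output is
\begin{equation*}
\proj{y}\otimes\proj{\psi_{i,j}} .
\end{equation*}
So the basis is announced, but the outcome is not.

The input of $\mathcal{T}$ is a \emph{helper} register $\mathbb{C}^d$. With $X$ the cyclic shift of the standard basis, indexed by $\mathbb{Z}_d$, we set
\begin{align*}
\mathcal{T}(\tau)&=(1-r)\,\tau\otimes\proj0+r\,\Delta(\tau)\otimes\proj1,\\
\Delta(\tau)&=\frac1d\sum_{z\in\mathbb{Z}_d}X^z\tau X^{-z}.
\end{align*}
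We say that a use is \emph{flagged} when the last register is $\ket1$. Note that $\Delta$ is a measurement in the eigenbasis of $X$. The output dimension of $\mathcal{N}$ is $D=2d(q+1)(K+q)\leq Ke^\kappa$.

\begin{remark}
The channel $\mathcal{M}$ is entanglement breaking, and $\mathcal{T}$ attains its capacity $\log d$ on the eigenvectors of $X$. By Shor's additivity theorem \cite{shor}, the capacity of $\mathcal{N}$ is attained by codewords with no entanglement at all.
\end{remark}

We first bound $E_0$. The idea is that, when all uses are flagged, no input can make the outcomes $j$ predictable. The output is then a mixture over many values of $j$, and the components $e_j$ behave almost like classical erasures.

\begin{lemma}
\label{lem:E0}
For all $\rho\geq0$, we have $E_0(\rho)\leq\min\{\rho\bar C,\ A+\rho B\}$, where
\begin{equation*}
\bar C=\log K+\kappa,\quad A=\log\frac1{pr}+\kappa,\quad B=\delta\log\frac1p+\kappa .
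\end{equation*}
\end{lemma}

\begin{IEEEproof}
The case $\rho=0$ is trivial, so let $\rho>0$. The maximally mixed $F$ gives $E_0(\rho)\leq\rho\log D\leq\rho\bar C$.

For the second bound, consider $n$ uses, with $n\geq1$ arbitrary. Let $\Xi$ be the projector onto the span of the vectors $e_{j_1}\otimes\cdots\otimes e_{j_n}$. Let $F$ be the state in which all flags equal $1$, the helpers and the labels $y$ are maximally mixed, and the remaining registers are in the state $\Xi/q^n$. Thus $F$ is a projector divided by $(dq(q+1))^n$.

Let $\tau$ be any input and $\bm{S}=\mathcal{N}^{\otimes n}(\tau)$. Then
\begin{equation*}
\bm{S}\geq r^n\,(\mathcal{M}\otimes\Delta)^{\otimes n}(\tau)\otimes\proj1^{\otimes n}.
\end{equation*}
Condition on the outcome $\bm{i}$ of the data measurements and on the outcome of the measurements $\Delta$. This writes $(\mathcal{M}\otimes\Delta)^{\otimes n}(\tau)$ as a convex combination of states, each of which is the tensor product of a pure state of the helpers and of a state
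\begin{equation*}
\frac1{(q+1)^n}\sum_{\bm{y}}\proj{\bm{y}}\otimes\omega_{\bm{y}},\quad
\omega_{\bm{y}}=\sum_{\bm{j}}P_{\bm{y}}(\bm{j})\proj{\psi_{\bm{i},\bm{j}}}.
\end{equation*}
Here $\psi_{\bm{i},\bm{j}}$ and $\phi_{\bm{y},\bm{j}}$ denote tensor products, and $P_{\bm{y}}(\bm{j})=\bra{\phi_{\bm{y},\bm{j}}}\zeta\ket{\phi_{\bm{y},\bm{j}}}$, where $\zeta$ is the conditional state of the $n$ controls. By \eqref{eq:design}, the average of $\sum_{\bm{j}}P_{\bm{y}}(\bm{j})^2$ over $\bm{y}$ is
\begin{equation*}
\Tr\left[(\zeta\otimes\zeta)\Big(\frac{\mathds{1}+W}{q+1}\Big)^{\otimes n}\right]\leq\Big(\frac2q\Big)^n .
\end{equation*}
So, however entangled $\zeta$ is, we can fix a $\bm{y}$ such that $P=P_{\bm{y}}$ satisfies $\sum_{\bm{j}}P(\bm{j})^2\leq(2/q)^n$. We claim that $\omega=\omega_{\bm{y}}$ then satisfies
\begin{equation}
\Tr\omega^{1-s}\Xi\geq\tfrac12\,p^n\,t^{-s},\qquad t=2^np^{(1-\delta)n}.
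\label{eq:claim}
\end{equation}

Regard $P$ as a diagonal matrix, with all matrix indices restricted to its support. Let $\Psi$ be the matrix with columns $\sqrt{P(\bm{j})}\,\psi_{\bm{i},\bm{j}}$, so that $\omega=\Psi\Psi^\dagger$. Since $\braket{\psi_{i,j}}{\psi_{i,j'}}$ equals $1$ for $j=j'$ and $1-p$ otherwise,
\begin{equation*}
\Gamma=\Psi^\dagger\Psi=P^{1/2}\big(p\mathds{1}+(1-p)J\big)^{\otimes n}P^{1/2},
\end{equation*}
where $J$ is the $q\times q$ all-ones matrix. In particular, $\Gamma$ is invertible. We have $\omega^{1-s}=\Psi\Gamma^{-s}\Psi^\dagger$ and $\Psi^\dagger\Xi\Psi=p^nP$, whence
\begin{equation}
\Tr\omega^{1-s}\Xi=p^n\Tr\Gamma^{-s}P .
\label{eq:gram}
\end{equation}

Expand the tensor power in $\Gamma$ according to the set $I$ of positions where the term $p\mathds{1}$ is chosen. The term of $\Gamma$ indexed by $I$ is positive semidefinite, has rank at most $q^{|I|}$, and has trace at most $p^{|I|}$. The terms with $|I|\leq(1-\delta)n$ have total rank at most $2^nq^{(1-\delta)n}$. The other terms have total trace at most $t$. By Weyl's inequality, the spectral projector $\Lambda$ of $\Gamma$ for the eigenvalues larger than $t$ has rank at most $2^nq^{(1-\delta)n}$. By the Cauchy--Schwarz inequality and \eqref{eq:qd},
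\begin{equation*}
\Tr\Lambda P\leq\Big[2^nq^{(1-\delta)n}\Big(\frac2q\Big)^n\Big]^{1/2}=\big(4q^{-\delta}\big)^{n/2}\leq\frac12 .
\end{equation*}
Since $\Gamma^{-s}\geq t^{-s}(\mathds{1}-\Lambda)$, equation \eqref{eq:gram} gives \eqref{eq:claim}.

We now use monotonicity and concavity in $\bm{S}$, and keep only the chosen $\bm{y}$ in each term of the convex combination. This gives
\begin{equation*}
\Tr\bm{S}^{1-s}F^s\geq\Big(\frac r{q+1}\Big)^{n(1-s)}\,\frac{p^n\,t^{-s}}{2\,(dq(q+1))^{ns}}
\end{equation*}
for every input $\tau$. Recalling that $(1+\rho)s=\rho$ and $(1+\rho)(1-s)=1$, we obtain
\begin{multline*}
\frac1nE_0^{(n)}(\rho)\leq\log\frac{q+1}r+(1+\delta\rho)\log\frac1p\\
+\rho\log\big(2dq(q+1)\big)+\frac{1+\rho}{n}\log2 .
\end{multline*}
The right hand side is at most $A+\rho B$ for every $n\geq1$.
\end{IEEEproof}

We will use three consequences of the lemma. Let $B<R\leq\bar C$. The function $\min\{\rho\bar C,A+\rho B\}-\rho R$ is largest at $\rho=A/(\bar C-B)$, so
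\begin{equation}
\Esp(R)\leq A\,\frac{\bar C-R}{\bar C-B}.
\label{eq:Espbound}
\end{equation}
Every $\rho>A/(R-B)$ is admissible in the definition of $\Ef(R)$, so
\begin{equation}
\Ef(R)\leq\frac{AR}{R-B}.
\label{eq:Efbound}
\end{equation}
Finally, if $R>A+B$, then $E_0(\rho)-\rho R<0$ for all $\rho\geq1$. Hence
\begin{equation}
\Esp(R)=\Er(R)\quad\text{for }R>A+B.
\label{eq:crit}
\end{equation}

We next show that a state entangled over the whole block reveals all the hidden outcomes, unless nearly all uses are flagged.

\begin{lemma}
\label{lem:code}
For every $n$ there is a state $\Phi$ of the $n$ controls and the $n$ helpers with the following property. If the input is $\ket{\bm{i}}\otimes\Phi$ and at most $(1-\delta)n$ uses are flagged, then the receiver can determine $\bm{j}$ without error and without acting on the registers that hold $\psi_{\bm{i},\bm{j}}$. More than $(1-\delta)n$ uses are flagged with probability at most $2^nr^{(1-\delta)n}$.
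\end{lemma}

\begin{IEEEproof}
A Hamming ball of radius $(1-\delta)n$ in $\mathbb{Z}_d^n$ contains at most $2^nd^{(1-\delta)n}$ points. By \eqref{eq:qd}, a greedy choice gives $q^n$ words $\bm{c}(\bm{w})\in\mathbb{Z}_d^n$, $\bm{w}\in\{1,\ldots,q\}^n$, whose mutual distances exceed $(1-\delta)n$. Put
\begin{equation*}
\Phi=q^{-n/2}\sum_{\bm{w}}\ket{\bm{w}}\otimes\ket{\bm{c}(\bm{w})}.
\end{equation*}

Let $I$ be the flagged set, which the receiver knows, and suppose that $|I|\leq(1-\delta)n$. The channel $\mathcal{T}^{\otimes n}$ shifts the helpers by a random vector $\bm{z}$ supported on $I$. Two distinct words cannot agree outside $I$, so the map $(\bm{w},\bm{z})\mapsto\bm{c}(\bm{w})+\bm{z}$ is injective. The receiver inverts this map coherently and discards $\bm{z}$. These operations commute with $\mathcal{M}^{\otimes n}$, which acts on other registers. We may therefore regard them as done first, in which case they leave the receiver's register maximally entangled with the controls. Measuring it in the complex conjugate of the announced basis $\{\phi_{\bm{y},\bm{j}}\}_{\bm{j}}$ gives $\bm{j}$. The last statement is a union bound over the possible flagged sets.
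\end{IEEEproof}

\section{Failure of the Sphere Packing Bound}

In this section we write $L=\log K$ and take $r=K^{-b}$. The symbol $o(1)$ refers to the limit $K\to\infty$ with $\delta$, $q$, $d$ and $b$ fixed.

\begin{theorem}
\label{th:main}
For every $0<\eta<1$ there are a finite dimensional quantum channel and a rate $R\geq(1-\eta)C$ such that $0<E(R)<\infty$,
\begin{equation*}
\Eloc(R)\leq\Esp(R)\leq\eta\,E(R),
\end{equation*}
and
\begin{equation*}
(1-\eta)\,\Ef(R)\leq E(R)\leq\Ef(R).
\end{equation*}
\end{theorem}

\begin{remark}
Thus no constant multiple of $\Esp$ bounds the reliability function of all quantum channels, and Theorem \ref{th:focus} cannot be improved by any constant factor. Moreover, the codes obtained from $\mathcal{N}^{\otimes k}$ with a fixed $k$ are locally entangled. So their best exponent does not approach $E(R)$ as $k\to\infty$.
\end{remark}

\begin{IEEEproof}
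Choose $\delta$ and $b$ such that $(1-\delta)^2b/(b+1)>1-\eta$. In the channel of Section \ref{sec:channel}, take $p=1/K$, and let the $u_i$ form a regular simplex, so that $\braket{u_i}{u_{i'}}=-1/(K-1)$ for $i\neq i'$. Then
\begin{equation*}
\braket{\psi_{i,j}}{\psi_{i',j}}=-\frac{1-p}{K-1}+p=0,\qquad i\neq i'.
\end{equation*}
A receiver who knows $\bm{j}$ can therefore read $\bm{i}$ without error. We use all the $K^n$ codewords $\ket{\bm{i}}\otimes\Phi$. By Lemma \ref{lem:code}, at the rate $R=L$ we have
\begin{equation*}
E(R)\geq(1-\delta)bL-\log2 .
\end{equation*}

On the other hand, $A=(b+1)L+\kappa$, $B=\delta L+\kappa$ and $\bar C=L+\kappa$. For large $K$ we have $B<R\leq\bar C$, and \eqref{eq:Espbound} and \eqref{eq:Efbound} give
\begin{align*}
\Esp(R)&\leq\frac{(b+1)\kappa}{1-\delta}+o(1),\\
\Ef(R)&\leq\Big(\frac{b+1}{1-\delta}+o(1)\Big)L .
\end{align*}
So $\Esp(R)$ stays bounded while $E(R)\to\infty$, and $E(R)\geq(1-\eta)\Ef(R)$ for large $K$. Also $C\leq\bar C=R+\kappa$, so $R/C\geq1-o(1)$. The inequality $E(R)\leq\Ef(R)$ is Theorem \ref{th:focus}. The inequality $\Eloc(R)\leq\Esp(R)$ follows from Theorem \ref{th:local}, since $\Esp$ is convex and finite on $(B,\infty)$, and hence continuous at $R$.
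\end{IEEEproof}

For a concrete case, take $\delta=1/2$, $q=257$, $d=514^2$, $K=2^{500}$ and $b=1$. In bits, we have $\kappa<37$. At the rate of $500$ bits per use, $E(R)\geq249$, while \eqref{eq:Espbound} gives $\Esp(R)<154$.

Theorem \ref{th:main} does not locate $R$ with respect to the critical rate. We now show that the regularized formula fails also above that rate, where it is exact for classical-quantum channels.

\begin{theorem}
\label{th:high}
For every $0<\eta<1/2$ there is a finite dimensional quantum channel with the following two properties.
\begin{enumerate}
\item $E(R)>\Esp(R)$ for all $R$ with $\eta C\leq R\leq(1-\eta)C$.
\item There is a rate $R\geq(1-\eta)C$ such that $\Esp(R)=\Er(R)$ and $E(R)>(2-\eta)\,\Esp(R)$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Put $b=\eta/8$. We choose $\delta<\eta/2$ below. In the channel of Section \ref{sec:channel}, take $p=K^{-1/2}$ and let the $u_i$ be orthonormal. We use $M$ codewords $\ket{\bm{i}_m}\otimes\Phi$, where the $\bm{i}_m$ are drawn independently and uniformly. The receiver chooses between two decoders according to the number of flags.

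Suppose first that at most $(1-\delta)n$ uses are flagged. By Lemma \ref{lem:code}, the receiver learns $\bm{j}$, and must then distinguish the pure states $\psi_{\bm{i}_m,\bm{j}}$. Their Gram matrix $G$ does not depend on $\bm{j}$: its entry $G_{mm'}$ is $p$ raised to the Hamming distance between $\bm{i}_m$ and $\bm{i}_{m'}$. The square root measurement \cite{hausladen} has error probability
\begin{equation*}
1-(G^{1/2})_{mm}^2\leq2\big(1-(G^{1/2})_{mm}\big)\leq\sum_{m'\neq m}G_{mm'}^2 ,
\end{equation*}
where we used $\sqrt x\geq(3x-x^2)/2$ for $x\geq0$. The expectation of the right hand side over the code is at most $M(1/K+p^2)^n=M(2/K)^n$.

Suppose now that more uses are flagged. The receiver measures each output of $\mathcal{M}$ with the projectors $\proj{u_1},\ldots,\proj{u_K}$ and their complement. Whatever $\bm{j}$ is, the result is a $K$-ary erasure channel with erasure probability $p$, independent of the flags. If $w$ symbols are erased, the probability that another codeword agrees with the remaining ones is at most
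\begin{equation*}
\min\{1,MK^{w-n}\}\leq(MK^{w-n})^{1/2}.
\end{equation*}
Since $\mathbb{E}\,K^{w/2}=(1-p+p\sqrt K)^n\leq2^n$, the expected error probability in this case is at most $M^{1/2}(2/\sqrt K)^n$.

Altogether, some code has average error probability at most
\begin{equation*}
M\Big(\frac2K\Big)^n+2^nr^{(1-\delta)n}M^{1/2}\Big(\frac2{\sqrt K}\Big)^n .
\end{equation*}
We take $M=2\lceil e^{nR}\rceil$ and discard the worse half of the codewords. This gives
\begin{equation}
E(R)\geq\min\Big\{L-R,\ (1-\delta)bL+\frac{L-R}2\Big\}-\log4 .
\label{eq:ach}
\end{equation}
In particular, $L-\log 4\leq C\leq L+\kappa$ for large $K$, so that $C/L\to1$.

For this channel $A=(1/2+b)L+\kappa$ and $B=\delta L/2+\kappa$. Write $R=xL$. Uniformly for $\eta/2\leq x\leq1$, equations \eqref{eq:ach} and \eqref{eq:Espbound} give
\begin{align}
\frac{E(R)}L&\geq\min\Big\{1-x,\ (1-\delta)b+\frac{1-x}2\Big\}-o(1),\label{eq:low}\\
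\frac{\Esp(R)}L&\leq\frac{1+2b}{2-\delta}\,(1-x)+o(1).\label{eq:up}
\end{align}
If we set $\delta=0$, the two terms in the minimum in \eqref{eq:low} exceed the main term of \eqref{eq:up} by $(1/2-b)(1-x)$ and by $bx$, respectively. Both differences are bounded away from zero for $\eta/2\leq x\leq1-\eta/2$. We choose $\delta>0$ so small that they remain so. For large $K$, this range of $x$ contains all the rates between $\eta C$ and $(1-\eta)C$, which proves the first property.

For the second property, take $x=1-b$. Then $R\geq(1-\eta)C$ for large $K$. Since $1-b>1/2+b+\delta/2$, we also have $R>A+B$ for large $K$, and so $\Esp(R)=\Er(R)$ by \eqref{eq:crit}. The minimum in \eqref{eq:low} equals $b$, and its ratio to the main term of \eqref{eq:up} is
\begin{equation*}
\frac{2-\delta}{1+2b}\geq2-\delta-4b>2-\eta .
\end{equation*}
This proves the second property for large $K$.
\end{IEEEproof}

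\begin{remark}
The two terms in \eqref{eq:ach} explain the failure. They come from two error events, which the code handles with two different slopes, $\rho=1$ and $\rho=1/2$. The Legendre transform $\Esp$ must use a single slope for both. With product codewords nothing is lost by doing so, because one event can be turned into the other a few channel uses at a time. With the state $\Phi$ there are no such intermediate events, since the hidden outcomes are all recovered until the threshold is crossed.
\end{remark}

\begin{remark}
Our channels depend on $\eta$, and their dimensions are large. We do not know whether a single channel can have $E(R)>\Esp(R)$ at rates arbitrarily close to its capacity. We also do not give a formula for $E(R)$ for general channels. Theorems \ref{th:local} and \ref{th:high} show that any such formula must account for entanglement that extends over a constant fraction of the block.
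\end{remark}

\end{document}
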